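\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}

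\begin{document}
\setcounter{tocdepth}{1}

\title[Explicit local-global principles for quadratic forms]{Explicit exponents in the local-global principle for representations of quadratic forms.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be a positive definite integral quadratic form in $n$ variables, of discriminant $D$. We prove the local-global principle for primitive representations by $Q$, in every codimension $k\geq 3$, for forms of minimum $\gg_n D^{A}$ with an explicit $A=O(n/k)$. The accompanying asymptotic formula saves a power of the minimum whose exponent depends only on $k$, and is within $5/8$ of the best possible such exponent. For almost all forms in the genus of $Q$ we determine the threshold for representability up to a factor $D^{\eps}$. The proof uses a spectral gap at one prime and congruences at many others; it does not use unipotent dynamics.
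\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{General comments.}

Let $Q$ and $Q'$ be positive definite, integer-valued quadratic forms on $\Z^n$ and $\Z^m$. A {\em representation} of $Q'$ by $Q$ is a linear map $\varphi:\Z^m\to\Z^n$ with $Q\circ\varphi=Q'$. It is {\em primitive} if its image is a direct summand, and $k=n-m$ is its {\em codimension}. We call $Q'$ {\em locally primitively representable} by $Q$ if there is a primitive representation over every $\Z_p$. The discriminant of $Q$ is the determinant of the bilinear form $(x,y)=Q(x+y)-Q(x)-Q(y)$, and $\min(Q')$ is the least nonzero value of $Q'$.

Ellenberg and Venkatesh \cite{EV} proved that there is a constant $c(Q)$ such that $Q$ represents every locally representable $Q'$ of squarefree discriminant with $\min(Q')\geq c(Q)$, provided that $k\geq7$; the published version has $k\geq5$. Squarefreeness forces all local representations to be primitive. Their proof rests on Ratner's theorem and gives no bound for $c(Q)$.

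The strongest result that we know of is due to Einsiedler, Lindenstrauss, Mohammadi and Wieser \cite{ELMW}. They treat primitive representations in all codimensions $k\geq3$, and show that $c(Q)\ll_n\disc(Q)^{A}$. They also give an asymptotic formula with relative error $\disc(Q)^{A}\min(Q')^{-1/A}$. Here $A$ is an unspecified function of $n$, which comes from a general effective equidistribution theorem. In particular, for fixed $k$, nothing prevents their saving from tending to zero as $n$ grows.

In this paper we give a different proof, which yields explicit exponents. The saving does not depend on $n$, and as a function of $k$ it is optimal up to an additive constant.

\subsection{Statement of theorems.}\label{sec:statement}

Means and proportions over a genus are taken with Siegel's weights, which are inversely proportional to the orders of the automorphism groups. Let $r(Q,Q')$ be the number of primitive representations of $Q'$ by $Q$, and let $\bar r(Q,Q')$ be its mean over the genus of $Q$. Siegel's formula expresses $\bar r(Q,Q')$ as a product of local densities. Put
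\[
\delta_3=\frac16,\qquad \delta_4=\frac14,\qquad
\delta_k=\begin{cases}\dfrac{k-3}{4}, & k\geq5\text{ odd},\\[2mm]
\dfrac{k-3}{4}-\dfrac1{2(k-2)}, & k\geq6\text{ even}.\end{cases}
\]

\begin{thm}\label{thm:main}
Let $Q$ be a positive definite form on $\Z^n$ of discriminant $D$. Let $k=n-m\geq3$, and put $A=2+n/(4\delta_k)$. Suppose that the form $Q'$ on $\Z^m$ is locally primitively representable by $Q$, and that $\min(Q')\geq D^A$. Then $\bar r(Q,Q')>0$ and, for every $\eps>0$,
\[
\frac{r(Q,Q')}{\bar r(Q,Q')}=1+O_{n,\eps}\Bigl(\bigl(\min(Q')/D^{A}\bigr)^{-\delta_k+\eps}\Bigr).
\]
In particular, there is an effective constant $C(n)$ such that $Q$ primitively represents $Q'$ as soon as $\min(Q')\geq C(n)D^A$.
\end{thm}

Thus $A=2+3n/2$ for $k=3$, $A=2+n$ for $k=4$, and $A\leq2+n/(k-4)$ for $k\geq5$. So $A$ stays bounded as long as the codimension is a fixed proportion of $n$.

No function of $k$ that exceeds $(k-1)/4$ can take the place of $\delta_k$ (see Section \ref{sec:problems}), and $(k-1)/4-\delta_k\leq5/8$ for all $k$. On the other hand, we do not claim that $A$ is optimal. We expect that it can be replaced by an absolute constant, but we have not been able to prove this.

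We can, however, find the true threshold if a small proportion of the genus is left out. Write $L=(\Z^n,Q)$ and $M=(\Z^m,Q')$. By a {\em type} we mean a family $\tau=(\tau_p)$ of primitive representations $\tau_p:M\otimes\Z_p\to L\otimes\Z_p$, one for each prime. For $L'$ in the genus of $L$, let $r_\tau(L')$ be the number of representations $\varphi:M\to L'$ such that, for every $p$, some isometry $L'\otimes\Z_p\to L\otimes\Z_p$ carries $\varphi$ to $\tau_p$. Let $\bar r_\tau$ be the mean of $r_\tau$. A type restricts to a type for each primitive sublattice $M'\subset M$, and we put
\[
R(\tau)=\min_{M'\neq0}\ \bar r_{\tau|M'}.
\]
A representation of $M$ restricts to one of $M'$. Hence the proportion of the genus on which $r_\tau>0$ is at most $R(\tau)$. The next theorem says that this is essentially the only obstruction.

\begin{thm}\label{thm:almostall}
Let $k=n-m\geq3$, let $Q'$ be locally primitively representable by $Q$, and let $\eps>0$.
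\begin{enumerate}
\item There is $c=c(n)>0$ such that, for every type $\tau$, the mean of $|r_\tau/\bar r_\tau-1|$ over the genus is $\ll_{n,\eps}D^{\eps}R(\tau)^{-c}$.
\item Let $D_0=\gcd(D,\disc\,Q')$. The mean of $|r(Q_1,Q')/\bar r(Q,Q')-1|$, over the forms $Q_1$ in the genus of $Q$, is
\[
\ll_{n,\eps}(D\min(Q'))^{\eps}\Bigl(\frac{\min(Q')}{D_0^2\,D^{1/(k-1)}}\Bigr)^{-\delta_k}.
\]
\end{enumerate}
\end{thm}

So, as $D\to\infty$ with $\eta>0$ fixed, almost no form in the genus has a representation of type $\tau$ if $R(\tau)\to0$, and almost every form has one if $R(\tau)\geq D^{\eta}$. When $D_0$ is bounded, almost every form in the genus represents $Q'$ once $\min(Q')\geq D^{1/(k-1)+\eta}$. The exponent $1/(k-1)$ cannot be lowered, for any $m$ and $k$; see Section \ref{sec:problems}.

\subsection{Idea of the proof.}

As in \cite{EV}, representations of $M$ by the genus of $L$ are parametrized by adelic orbits of a spin group $H$ in $k$ variables, inside a spin group $G$ in $n$ variables. One has to show that such an orbit is evenly spread over the genus.

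\subsubsection{Almost all classes.}
Take two random points of the orbit that lie over the same lattice and are very close at a prime $\ell$. Their relative position at another prime $q$ commutes with $H(\Q_\ell)$. Averaging over $H(\Q_\ell)$ therefore shows that the orbit measure is almost invariant under every relative position at $q$ that occurs often. If these positions generate a large group for some $q$, equidistribution follows.

If they do not, then for many primes $q$ the two representations send some subspace of $M/qM$ to the same place. A nonzero integer has few prime factors, so the same thing happens for a rational subspace. This means that some sublattice $M'$ has been embedded in only a few ways. We then fix $M'$ and repeat the argument in its orthogonal complement. The process can only end by contradicting the mass formula.

\subsubsection{Every class.}
The first step is sharp in the discriminant, so we can apply it to the genus of a sublattice $L'\subset L$ of very large index, about $\min(Q')^{(k-1)/2}$. A lattice in the genus of $L'$ lies in many lattices of the genus of $L$. By a spectral estimate, it usually lies in a copy of $L$ itself. If it also represents $M$, then so does $L$.

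\subsection{Connection to existing work.}

For $n\geq2m+3$ the local-global principle is due to Hsia, Kitaoka and Kneser \cite{HKK}; see \cite{CI} for effective results. Schulze-Pillot \cite{SP} weakened the local hypotheses of \cite{EV}. Before \cite{ELMW}, asymptotic formulas were obtained by Raghavan \cite{Raghavan} for $n\geq2m+3$ when $Q'$ has comparable successive minima, by Kitaoka \cite{Kitaoka} for $m=2$ and $n\geq7$, and by Dietmann and Harvey \cite{DH} for $n$ large in terms of $m$ and the shape of $Q'$. For $m=1$, analytic methods give better thresholds than Theorem \ref{thm:main}; see \cite{Watson,BD}. In codimension two, which we do not treat, see Kim, Wieser and Yang \cite{KWY}.

Several of our ingredients are borrowed. The adelic framework goes back to Kneser \cite{Kneser} and Weil, and our use of it follows \cite{EV,ELMW}. Extracting extra invariance from two nearby generic points is basic to Ratner's work. It was made effective, by means of a spectral gap, in \cite{EMV,EMMV,ELMW}. In those papers the displacement is produced by unipotent shearing at the place where one averages. Here it sits at a different place, and a count of prime factors, in the spirit of Gallagher's larger sieve \cite{Gallagher}, replaces the closing lemma. Lemma \ref{lem:stages} is a version of \cite[Theorem 1.2]{ELMW}. Passing to a deeper level and then applying a spectral gap is a feature of Linnik's method as presented in \cite{EMiV}. Finally, Theorem \ref{thm:almostall}(1) has the shape of Bollob\'as's theorem \cite{Bollobas} on the appearance of a fixed subgraph in a random graph.

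\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Section \ref{sec:lattices} fixes notation, and Section \ref{sec:props} states two equidistribution results, Propositions \ref{prop:point} and \ref{prop:mean}. Section \ref{sec:implies} deduces Theorem \ref{thm:main} from the first, and Section \ref{sec:amplify} deduces the first from the second. Section \ref{sec:reduction} reduces the second to a dichotomy, which is proved in Sections \ref{sec:dichotomy} and \ref{sec:twolemmas}. The spectral and volume estimates are proved in the Appendix.

The letters $C$ and $c$ denote positive constants that depend only on $n$ and may change from one occurrence to the next. Implied constants depend only on $n$, and on $\eps$ or $\eta$ where these appear.

\subsection{Lattices, levels, volumes.}\label{sec:lattices}

Let $(V,Q)$ be a positive definite quadratic space over $\Q$ of dimension $n\geq3$. Let $L\subset V$ be a lattice of full rank with $Q(L)\subset\Z$. Determinants and duals refer to the bilinear form $(x,y)$. We write $D=\det L$, $L^{\#}$ for the dual lattice, and $L_p=L\otimes\Z_p$.

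Put $\G=\Spin(V)$ and $X=\G(\Q)\backslash\G(\Af)$. This is a compact space, with an invariant probability measure $\mu$. The group $\G(\Af)$ acts on lattices, and it acts on functions by $(gf)(x)=f(xg)$. For a compact subgroup $J$, we write $\Pi_J$ for averaging over $J$. The functions of mean zero in $L^2(X)$ form the subspace $L_0^2(X)$.

Let $K^+(L)\subset\G(\Af)$ be the stabilizer of $L$. Let $K(L)$ be the subgroup of those $g$ with $(g_p-1)L_p^{\#}\subset L_p$ for all $p$. A {\em level} for $L$ is a group $K=\prod_pK_p$ with $K(L)\subset K\subset K^+(L)$.

For a subspace $U\subset V$ of codimension at least $3$, the pointwise stabilizer of $U$ in $\G$ is $\G_U=\Spin(U^\perp)$. We regard $X_U=\G_U(\Q)\backslash\G_U(\Af)$ as a subset of $X$, and its invariant probability measure $\mu_U$ as a measure on $X$. Put
\[
L_U=L\cap U^\perp,\quad K_U=K\cap\G_U(\Af),\quad d(U)=\det(L\cap U),\quad d^{\#}(U)=\det(L^{\#}\cap U).
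\]
Orthogonal projection maps $L^{\#}$ onto $L_U^{\#}$, with kernel $L^{\#}\cap U$. Also $(L^{\#}\cap U)/(L\cap U)$ embeds in $L^{\#}/L$. Hence (cf.\ \cite{Nikulin})
\begin{equation}\label{eq:dets}
\det L_U=D\,d^{\#}(U),\qquad D^{-2}d(U)\leq d^{\#}(U)\leq d(U),\qquad K(L)_U=K(L_U).
\end{equation}
In particular, $K_U$ is a level for $L_U$.

Let $v_K(U)$ be the volume of $X_U$ for the Haar measure that gives $K_U$ volume $1$. Finite subgroups of $\G(\Q)$ have order $O(1)$, by Minkowski's theorem. So
\begin{equation}\label{eq:atoms}
\text{every point of $X_U/K_U$ has $\mu_U$-measure $\asymp1/v_K(U)$.}
\end{equation}
We need the following form of the mass formula, proved in Section \ref{app:volume}.

\begin{lemma}\label{lem:mass}
If $j=\dim U\leq n-3$, then
\[
(\det L_U)^{(n-j-1)/2-\eps}\ll v_{K(L)}(U)\ll(\det L_U)^{(n-j-1)/2+\eps}.
\]
\end{lemma}

With \eqref{eq:dets}, this gives the crude bounds
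\begin{equation}\label{eq:crude}
(d(U)/D)^{1/2}\ll v_{K(L)}(U)\ll(D\,d(U))^{n/2}.
\end{equation}

\subsection{Two equidistribution statements.}\label{sec:props}

From now on $W\subset V$ is a nonzero subspace of codimension at least $3$. For a compact open subgroup $B\subset\G(\Af)$, let $\rho_B$ be the density of $\mu_W$ with respect to $\mu$ on the finite set $X/B$. For $U\subset W$, put
\[
\|\mu_W-\mu_U\|_B=\sup_f|\mu_W(f)-\mu_U(f)|,
\]
where $f$ runs over the $B$-invariant functions on $X$ with $|f|\leq1$. Thus $\|\mu_W-\mu\|_B=\|\rho_B-1\|_1$. Finally put $\theta_k=2\delta_k/(k-1)$, and note that $\theta_k<1/2$.

\begin{prop}\label{prop:point}
Let $W$ have codimension at least $k\geq3$. Let $N\geq1$, and suppose that every nonzero subspace $U\subset W$ satisfies
\begin{equation}\label{eq:hyp}
d^{\#}(U)^{n-j-1}\geq(DN^2)^j,\qquad j=\dim U.
\end{equation}
Then, for every $K(L)$-invariant set $E\subset X$,
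\[
\bigl|\mu_W(E)^{1/2}-\mu(E)^{1/2}\bigr|\ll(DN)^{\eps}N^{-\theta_k}.
\]
\end{prop}

\begin{prop}\label{prop:mean}
Let $K$ be a level for $L$, and put $R=\min_{0\neq U\subset W}v_K(U)/v_K(0)$. Then
\[
\|\mu_W-\mu\|_K\ll(\log4D)^{C}R^{-c}.
\]
\end{prop}

\subsection{Proposition \ref{prop:point} implies Theorem \ref{thm:main}.}\label{sec:implies}

Let $L=(\Z^n,Q)$ and $M=(\Z^m,Q')$, where $k\geq3$ and $Q'$ is locally primitively representable by $Q$. Let $\Y$ be the variety of isometric embeddings $M\otimes\Q\to V$. By the Hasse--Minkowski theorem, $\Y(\Q)$ is nonempty. The group $\G(\Q)$ is transitive on $\Y(\Q)$, and $\G(\Af)$ is transitive on $\Y(\Af)$. This follows from Witt's theorem and the description of spinor norms in dimension at least $3$ \cite[91:6, 92:5, 101:8]{OMeara}. In particular, the orbits of a level on $\Y(\Af)$ are open.

For a compact open set $\sP\subset\Y(\Af)$, put
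\[
r_{\sP}(x)=\#\bigl(\Y(\Q)\cap x\sP\bigr),\qquad\vol(\sP)=\int_Xr_{\sP}\,d\mu.
\]

\begin{lemma}\label{lem:unfold}
The function $\vol$ is invariant under $\Or_V(\Af)$. Let $\sO$ be an orbit of a level $K$. Choose $\varphi\in\Y(\Q)$ and $g\in\G(\Af)$ with $g^{-1}\varphi\in\sO$. Let $W$ be the image of $\varphi$, and let $K'=gKg^{-1}$, which is a level for $gL$. Then
\[
\vol(\sO)=v_{K'}(W)/v_{K'}(0),\qquad r_{\sO}(xg)=\vol(\sO)\,\rho_{K'}(x).
\]
\end{lemma}

\begin{proof}
By construction $\vol$ is a $\G(\Af)$-invariant measure on $\Y(\Af)$. Such a measure is unique up to a scalar, so $\Or_V(\Af)$ multiplies it by a positive character. Every square in $\Or_V(\Af)$ lifts to $\G(\Af)$, so this character is trivial.

Since $g\sO=K'\varphi$, the number $r_{\sO}(xg)$ counts the cosets $\gamma\in\G_W(\Q)\backslash\G(\Q)$ with $\gamma x\in\G_W(\Af)K'$. Unfolding gives, for every $K'$-invariant function $f$,
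\[
v_{K'}(0)\int_Xf(x)\,r_{\sO}(xg)\,d\mu(x)=v_{K'}(W)\,\mu_W(f).\qedhere
\]
\end{proof}

The mean of a class function $F$ over the genus of $L$ is the integral of $F(gL)$ against the invariant probability measure $dg$ on $\Or_V(\Q)\backslash\Or_V(\Af)$. By the uniqueness of that measure, the mean also equals
\begin{equation}\label{eq:genus}
\int\!\!\int_XF(xgL)\,d\mu(x)\,dg.
\end{equation}
Let $\sP$ be the set of families of primitive representations $M_p\to L_p$. Then $r_{\sP}(x)$ is the number of primitive representations of $M$ by $xL$. By \eqref{eq:genus} and the invariance of $\vol$, we have $\bar r(Q,Q')=\vol(\sP)>0$.

Split $\sP$ into finitely many $K(L)$-orbits. By Lemma \ref{lem:unfold}, the ratio $r(Q,Q')/\bar r(Q,Q')$ is a convex combination of values of densities $\rho_{K(gL)}$, attached to subspaces $W$ with $gL\cap W\cong M$. We rename $gL$ as $L$. It is then enough to estimate $\rho=\rho_{K(L)}$ uniformly on $X$, when $L\cap W\cong M$.

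By Hermite's inequality and \eqref{eq:dets}, a subspace $U\subset W$ of dimension $j\geq1$ has
\[
d^{\#}(U)\geq y^j,\qquad\text{where }y=c\min(Q')/D^2.
\]
Define $N>0$ by $DN^2=y^{k-1}$. If $N\geq1$, then $y\geq1$, and \eqref{eq:hyp} holds because $n-j-1\geq k-1$. Apply Proposition \ref{prop:point} to a single $K(L)$-orbit $E$, and divide by $\mu(E)^{1/2}$. By \eqref{eq:atoms} and Lemma \ref{lem:mass}, we get
\[
|\rho^{1/2}-1|\ll(D\min(Q'))^{\eps}D^{(n-1)/4}N^{-\theta_k}.
\]
If $N<1$ the same bound holds, simply because $\rho\leq1/\mu(E)$ on $E$.

Write $\min(Q')=D^AZ$ with $Z\geq1$. Then
\[
N^{-\theta_k}=D^{\theta_k/2}y^{-\delta_k}\asymp D^{\theta_k/2-n/4}Z^{-\delta_k}.
\]
So $|\rho^{1/2}-1|\ll(DZ)^{\eps}D^{(2\theta_k-1)/4}Z^{-\delta_k}$. Since $\theta_k<1/2$, it follows for small $\eps$ that $|\rho-1|\ll Z^{-\delta_k+\eps}$. This proves Theorem \ref{thm:main}. \qed

\subsection{Reduction of Proposition \ref{prop:point} to Proposition \ref{prop:mean}.}\label{sec:amplify}

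We need two lemmas. The first lets us assume that $d(W)$ is not too large. It is proved in Section \ref{sec:reduction}.

\begin{lemma}\label{lem:stages}
For every $P\geq2D$ there is a subspace $U\subset W$, possibly zero, with $d(U)\leq P^{C}$ and $\|\mu_W-\mu_U\|_{K(L)}\ll1/P$.
\end{lemma}

The second supplies the sublattice $L'$. It is proved in Section \ref{app:amplifier}.

\begin{lemma}\label{lem:amplifier}
Let $W$ have codimension at least $k\geq3$. Put $s=3$ if $k\leq4$, and $s=\lfloor(k-1)/2\rfloor$ if $k\geq5$. Let $\ell\geq7$ be a prime not dividing $D\,d(W)$. There are a sublattice $L'\subset L$ of index $\ell^s$, with $L'^{\#}\cap W=L^{\#}\cap W$, and a compact subgroup $J\subset\G_W(\Q_\ell)$ preserving $L'$, such that
\[
\|\Pi_JF\|_2\ll\ell^{-s\theta_k}\|F\|_2
\]
for every $F$ in $L^2_0(X)$ or in $L^2_0(X_W)$ that is fixed by $K(L)\cap\G_W(\Q_\ell)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:point}]
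Put $P=2DN$. Replacing $W$ by the subspace of Lemma \ref{lem:stages} changes $\mu_W(E)^{1/2}$ by $O(P^{-1/2})$, which is acceptable. If that subspace is zero we are done, and otherwise it inherits the hypotheses. So we may assume that $d(W)\leq P^C$. We may also assume that $N\geq P^{2\eps}$ and that $P$ is large in terms of $n$ and $\eps$, since otherwise the assertion is trivial.

The integer $D\,d(W)$ has $O(\log P)$ prime factors. By Chebyshev's estimates there is therefore a prime $\ell\geq7$, not dividing it, with
\[
2^{-s}NP^{-\eps}\leq\ell^s\leq NP^{-\eps}.
\]
Take $L'$ and $J$ from Lemma \ref{lem:amplifier}. Then $D'=\det L'$ satisfies $D'\leq DN^2P^{-2\eps}\leq P^2$. For $U\subset W$ of dimension $j\geq1$, \eqref{eq:dets} and \eqref{eq:hyp} give
\[
\frac{(\det L'_U)^{(n-j-1)/2}}{D'^{(n-1)/2}}=\frac{d^{\#}(U)^{(n-j-1)/2}}{D'^{j/2}}\geq P^{\eps}.
\]
Lemma \ref{lem:mass}, used with a much smaller $\eps$, shows that $v_{K(L')}(U)/v_{K(L')}(0)\gg P^{\eps/2}$. Since $P$ is large, Proposition \ref{prop:mean} gives
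\begin{equation}\label{eq:half}
\|\mu_W-\mu\|_{K(L')}\leq1/2.
\end{equation}

Let $F=\Pi_J1_E$. For $h\in J$, the function $h1_E$ is invariant under $K(hL)$. This group contains $K(L')$, because $L'\subset hL$. So $F$ is $K(L')$-invariant. By Lemma \ref{lem:amplifier}, there is $\lambda\ll P^{\eps}N^{-\theta_k}$ such that
\[
\|F-\mu(E)\|_{L^2(\mu)}\leq\lambda\mu(E)^{1/2},\qquad\|F-\mu_W(E)\|_{L^2(\mu_W)}\leq\lambda\mu_W(E)^{1/2}.
\]
The set where $|F-\mu(E)|\leq3\lambda\mu(E)^{1/2}$ has $\mu$-measure at least $8/9$. By \eqref{eq:half}, its $\mu_W$-measure exceeds $1/9$. It therefore meets the set where $|F-\mu_W(E)|\leq3\lambda\mu_W(E)^{1/2}$. Evaluating $F$ at a common point, we find
\[
|\mu_W(E)-\mu(E)|\leq3\lambda\bigl(\mu_W(E)^{1/2}+\mu(E)^{1/2}\bigr).
\]
Hence $|\mu_W(E)^{1/2}-\mu(E)^{1/2}|\leq3\lambda$.
\end{proof}

\subsection{Reduction of Proposition \ref{prop:mean} to a dichotomy.}\label{sec:reduction}

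Put $\Delta=4D\,d(W)$.

\begin{prop}\label{prop:dichotomy}
Let $K$ be a level for $L$, and let $P\geq1$ and $\eta>0$. Let $E\subset X/K$ satisfy $\mu_W(E)\geq\eta$. Then at least one of the following holds.
\begin{enumerate}
\item $\|\mu_W-\mu\|_K\ll(\log\Delta)^CP^{-1/2}$.
\item There are a nonzero subspace $U\subset W$ with $d(U)\leq\Delta^C$, and a set $E'\subset X_U/K_U$, such that $\#E'\ll P^C\,\#E$ and $\mu_W(E')\geq c\eta$.
\end{enumerate}
\end{prop}

Assuming this, we first prove Proposition \ref{prop:mean} with $\Delta$ in place of $4D$:
\begin{equation}\label{eq:weak}
\|\mu_W-\mu\|_K\ll(\log\Delta)^CR^{-c}.
\end{equation}

\begin{proof}[Proof of \eqref{eq:weak}]
Fix $P\geq1$. Start with $U_0=0$ and $E_0=X/K$, so that $\#E_0\ll v_K(0)$ by \eqref{eq:atoms}. Suppose that we have found $U_i\subsetneq W$ with $d(U_i)\leq\Delta^C$, and $E_i\subset X_{U_i}/K_{U_i}$. Apply Proposition \ref{prop:dichotomy} in the space $U_i^\perp$, to the lattice $L_{U_i}$, the level $K_{U_i}$, the subspace $W\cap U_i^\perp$ and the set $E_i$. The measure attached to this subspace is again $\mu_W$. By \eqref{eq:dets}, applied to $L$ and to $L\cap W$, the new value of $\Delta$ is at most $\Delta\,d(U_i)^2$.

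If (1) holds, we stop. If (2) holds, we put $U_{i+1}=U_i\oplus U$ and $E_{i+1}=E'$; note that $d(U_{i+1})\leq d(U_i)d(U)$. We also stop if $U_{i+1}=W$.

After at most $\dim W$ steps, we have a subspace $U\subset W$ and a set $E\subset X_U/K_U$ with
\[
\#E\ll P^{C}v_K(0),\qquad\mu_W(E)\geq c_1=c_1(n)>0.
\]
Moreover the distance between $\mu_W$ and $\mu_U$ on $X_U/K_U$ is $O((\log\Delta)^CP^{-1/2})$. If this distance exceeds $c_1/2$, then the bound
\begin{equation}\label{eq:withP}
\|\mu_W-\mu\|_K\ll(\log\Delta)^CP^{-1/2}
\end{equation}
is trivial. Otherwise $\mu_U(E)\geq c_1/2$, and \eqref{eq:atoms} gives $v_K(U)\leq C_1P^{C_1}v_K(0)$ for some $C_1=C_1(n)$.

We may assume that $R\geq2C_1$, and choose $P$ so that $C_1P^{C_1}=R/2$. The definition of $R$ then forces $U=0$. So \eqref{eq:withP} holds in either case, and \eqref{eq:weak} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stages}]
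We use induction on $m=\dim W$, with $K=K(L)$. Put $Z=d(W)$, and let $C_0=C_0(n)$ be large. If $Z\leq P^{C_0}$, take $U=W$.

Otherwise put $\beta_j=\frac12(4n)^{j-m}$. Choose $U\subset W$, of the largest possible dimension $j$, with $d(U)\leq Z^{\beta_j}$. The zero subspace qualifies and $W$ does not. Every $U'$ with $U\subsetneq U'\subset W$ has $d(U')>Z^{4n\beta_j}$. As $C_0$ is large we have $D\leq Z^{\beta_0}$, so \eqref{eq:crude} gives
\[
v_K(U')/v_K(U)\gg Z^{3n\beta_j/2}D^{-(n+1)/2}\geq Z^{\beta_0}.
\]
Now apply \eqref{eq:weak} in the space $U^\perp$, where the value of $\Delta$ is at most $4DZ^3$. We obtain
\[
\|\mu_W-\mu_U\|_K\ll(\log Z)^CZ^{-c\beta_0}\ll1/P,
\]
again because $C_0$ is large. If $U=0$ we are done. If not, apply the inductive hypothesis to $U$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mean}]
We may assume that $R\geq1$. Apply Lemma \ref{lem:stages} with $P=2DR$. If the resulting subspace $U$ is zero, we are done. Otherwise \eqref{eq:weak}, applied to $U$, gives $\|\mu_U-\mu\|_K\ll(\log4DR)^CR^{-c}$. The proposition follows, with a smaller $c$.
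\end{proof}

\subsection{Proof of Proposition \ref{prop:dichotomy}.}\label{sec:dichotomy}

Put $M=L\cap W$ and $m=\dim W$. Call a prime $p$ {\em good} if $p\geq19$ and $p\nmid\Delta$. For such $p$, the lattice $L_p$ is the orthogonal sum of the unimodular lattices $M_p$ and $(L_W)_p$, and $K_p$ is its full stabilizer. Let $K_p(p^i)\subset K_p$ be the subgroup that acts trivially on $L/p^iL$. Let $K[p^i]$ be the group of $\kappa\in K$ with $\kappa_p\in K_p(p^i)$. Put $H_p=K_p\cap\G_W(\Q_p)$.

We shall use three lemmas. The first is proved in Section \ref{app:decay}, and the other two in Section \ref{sec:twolemmas}.

\begin{lemma}\label{lem:gap}
For each good $p$ there is $a_p\in\G_W(\Q_p)$, with $a_p^{\pm1}L_p\subset p^{-2}L_p$, such that:
\begin{enumerate}
\item $\|\Pi_{H_p}a_pF\|_2\leq3p^{-1}\|F\|_2$ for all $H_p$-invariant $F\in L^2_0(X_W)$;
\item $|\langle a_p^4F,F\rangle|\leq\frac12\|F\|_2^2$ for all $K_p(p)$-invariant $F\in L^2_0(X)$.
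\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:group}
Let $q$ be good, and let $\Sigma\subset K_q$ be an open subgroup containing $H_q$. Then either $\Sigma\supset K_q(q)$, or some subgroup of index at most $n$ in $\Sigma$ preserves a nonzero subspace of $M/qM\subset L/qL$.
\end{lemma}

An element $g=\gamma h$, with $\gamma\in\G(\Q)$ and $h\in\G_W(\Af)$, restricts on $W$ to the rational embedding $\gamma|_W$. So $gU$ is a subspace of $V$ for every subspace $U\subset W$.

\begin{lemma}\label{lem:lift}
Let $s\leq m$. For $1\leq t\leq s$, let $g_t,g_t'\in\G(\Q)\G_W(\Af)$ satisfy $g_t^{-1}g_t'\in K$. Let $W_s$ be the largest subspace of $W$ with $g_tW_s=g'_tW_s$ for all $t\leq s$. Then $d(W_s)\leq\Delta^C$. If $W_s=0$, there are only $O(\log\Delta)$ primes $q$ for which the elements $(g_t^{-1}g'_t)_q$ preserve a common nonzero subspace of $M/qM$.
\end{lemma}

Let $C_2=C_2(n)$ be large. By Chebyshev's estimates there is a set $\sQ$ of at least $C_2\log\Delta$ good primes, all of size $O((\log\Delta)^2)$. We may assume that $P$ exceeds a large multiple of $(\log\Delta)^2$, since otherwise alternative (1) is trivial. There is then a good prime $\ell\in[P,2P]$ that is not in $\sQ$.

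\subsubsection{A random pair of points.}
Choose representatives $x_i\in\G(\Af)$ for the points of $E$, and put $\Omega=\bigsqcup_ix_iK$. The map $\Omega\to X$ is a finite covering of its image. Restrict $\mu_W$ to that image, normalize it, and lift it uniformly along the fibers. This gives a probability measure $\nu$ on $\Omega$, supported in $\G(\Q)\G_W(\Af)$. Its image in $X$ is at most $\eta^{-1}\mu_W$.

A {\em cell} is a coset $gK[\ell^4]$ contained in $\Omega$. There are at most $\ell^{4n^2}\#E$ cells. Choose a cell at random according to $\nu$. Then choose $g$ and $g'$ independently according to $\nu$ conditioned on that cell. Each of $g,g'$ has law $\nu$, and $\kappa=g^{-1}g'$ lies in $K[\ell^4]$.

\subsubsection{Almost invariance.}
Fix $q\in\sQ$. Put $B=K[q^{17}]$, and let $I=[K:B]\leq q^{17n^2}$. For $\sigma\in K_q$, put
\[
\partial(\sigma)=\|\sigma\rho_B-\rho_B\|_1=\sup_f|\mu_W(\sigma f)-\mu_W(f)|,
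\]
where $f$ runs over the $B$-invariant functions with $|f|\leq1$. The function $\partial$ is subadditive, it factors through $K_q/K_q(q^{17})$, and it vanishes on $H_q$.

Let $\sA=\Pi_{H_\ell}a_\ell$. For $f$ as above, Lemma \ref{lem:gap}(1) gives
\begin{equation}\label{eq:generic}
\int|\sA f-\mu_W(f)|\,d\nu\leq\frac{3}{\eta\ell}.
\end{equation}
The operator $\sA$ commutes with translations that are trivial at $\ell$. Also $a_\ell^{-1}K_\ell(\ell^4)a_\ell\subset K_\ell$. Hence $\sA f$ is invariant under $B\cap K[\ell^4]$. So, on the event that $\kappa_q\in\sigma K_q(q^{17})$,
\[
\sA f(g')=\sA f(g\sigma)=\sA(\sigma f)(g).
\]
On this event we therefore have
\[
|\mu_W(\sigma f)-\mu_W(f)|\leq|\sA(\sigma f)(g)-\mu_W(\sigma f)|+|\sA f(g')-\mu_W(f)|.
\]
Let $\pi(\sigma)$ be the probability of the event. Integrate over the event, and use \eqref{eq:generic} for $f$ and for $\sigma f$. We obtain
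\[
\pi(\sigma)\,\partial(\sigma)\leq\frac6{\eta\ell}.
\]

Let $\Sigma_q$ be the group generated by $H_q$, by $K_q(q^{17})$, and by all $\sigma$ with $\pi(\sigma)\geq1/(2I)$. Modulo $K_q(q^{17})$, each element of $\Sigma_q$ is a product of at most $I$ of these generators. Consequently
\begin{equation}\label{eq:Sigma}
\Prob(\kappa_q\in\Sigma_q)\geq\frac12,\qquad\text{and}\qquad\partial\leq\xi:=\frac{12I^2}{\eta\ell}\ \text{ on }\Sigma_q.
\end{equation}

\subsubsection{The case where some $\Sigma_q$ contains $K_q(q)$.}
Put $K_1=K[q]$ and $\rho=\rho_{K_1}$. Averaging \eqref{eq:Sigma} over $K_q(q)$ gives $\|\rho_B-\rho\|_1\leq\xi$. Applying $\Pi_{B'}$, we get $\|\rho_{B'}-\rho\|_1\leq\xi$ for every group $B'$ between $B$ and $K_1$.

Let $a=a_q^4$, $B'=K_1\cap a^{-1}K_1a$ and $B''=aB'a^{-1}$. Since $a^{\pm1}L_q\subset q^{-8}L_q$, both groups lie between $B$ and $K_1$. Since $\mu_W$ is $a$-invariant, $a\rho_{B'}=\rho_{B''}$. Therefore $\|a\rho-\rho\|_1\leq2\xi$.

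Put $F=\rho^{1/2}$ and $F_0=F-\mu(F)$. By Lemma \ref{lem:gap}(2),
\[
\|F_0\|_2^2\leq\|aF-F\|_2^2\leq\|a\rho-\rho\|_1\leq2\xi.
\]
As $\|F\|_2=1$, we have $\|F-1\|_2^2=2(1-\mu(F))\leq2\|F_0\|_2^2\leq4\xi$. Hence
\[
\|\mu_W-\mu\|_K\leq\|\rho-1\|_1\leq\|F-1\|_2\|F+1\|_2\leq4\xi^{1/2}\ll(\log\Delta)^CP^{-1/2}.
\]
This is alternative (1).

\subsubsection{The case where no $\Sigma_q$ contains $K_q(q)$.}
For each $q\in\sQ$, Lemma \ref{lem:group} gives a subgroup $\Sigma'_q\subset\Sigma_q$, of index at most $n$, that preserves a nonzero subspace of $M/qM$. We take $\Sigma_q'$ to be the full stabilizer of that subspace in $\Sigma_q$, so that it is open. Given the cell, $g_q$ and $g'_q$ are independent with the same law. Each left coset of $\Sigma_q$ is a union of at most $n$ left cosets of $\Sigma'_q$. So \eqref{eq:Sigma} and the Cauchy--Schwarz inequality give $\Prob(\kappa_q\in\Sigma'_q)\geq1/(2n)$.

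Take $m$ independent copies $(g_t,g'_t)$ of the pair $(g,g')$, and put $\beta=(2n)^{-m}$. For each $q\in\sQ$, the probability that all the $(g_t^{-1}g'_t)_q$ lie in $\Sigma'_q$ is at least $\beta$. Hence, with probability at least $\beta/2$, this happens for at least $\beta\,\#\sQ/2$ primes $q\in\sQ$ at once. As $C_2$ is large, Lemma \ref{lem:lift} then shows that $W_m\neq0$. In that case two consecutive terms of the chain $W=W_0\supset W_1\supset\dots\supset W_m$ are equal.

So there is an $s$ with $\Prob(W_s=W_{s-1}\neq0)\geq\beta/(2m)$. The pair $(g_s,g'_s)$ is independent of $W_{s-1}$. Therefore some nonzero value $U$ of $W_{s-1}$ satisfies
\begin{equation}\label{eq:collide}
\Prob(gU=g'U)\geq\beta/(2m).
\end{equation}
By Lemma \ref{lem:lift}, $d(U)\leq\Delta^C$.

In each cell select a most likely value of $gU$. Let $\Omega'$ be the set of $g$ in the support of $\nu$ for which $gU$ takes the selected value. By \eqref{eq:collide}, $\nu(\Omega')\geq\beta/(2m)$. Let $E'$ be the image of $\Omega'$ under the maps $\Omega'\to X_W\to X_U/K_U$. Then $\mu_W(E')\geq\eta\beta/(2m)$.

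It remains to bound $\#E'$. For $g\in\Omega'\cap x_iK$, the map $g|_U$ is an isometry from $L\cap U$ onto $x_iL\cap gU$. Since $L\cap U$ has $O(1)$ automorphisms, $g|_U$ takes $O(1)$ values on the part of $\Omega'$ in any one cell. Suppose that $g=\gamma h$ and $g'=\gamma'h'$ lie in one cell and agree on $U$, where $\gamma,\gamma'\in\G(\Q)$ and $h,h'\in\G_W(\Af)$. Then $\gamma'^{-1}\gamma\in\G_U(\Q)$ and $g^{-1}g'\in K_U$, and
\[
h'=(\gamma'^{-1}\gamma)\,h\,(g^{-1}g').
\]
So $g$ and $g'$ have the same image in $X_U/K_U$. Thus $\#E'\ll\ell^{4n^2}\#E$, which is alternative (2). \qed

\subsection{Proofs of Lemmas \ref{lem:group} and \ref{lem:lift}.}\label{sec:twolemmas}

We identify the second exterior power of a quadratic space with its orthogonal Lie algebra, by $(x\wedge y)(z)=(x,z)y-(y,z)x$. Then $[Y,x\wedge y]=Yx\wedge y+x\wedge Yy$.

\begin{proof}[Proof of Lemma \ref{lem:group}]
Write $\bar V=L/qL=\bar W\perp\bar T$, where $\bar W=M/qM$ and $\dim\bar T\geq3$. Put $\fg=\wedge^2\bar V$ and $\fh=\wedge^2\bar T$, and let $\fs=\sum_{\sigma\in\Sigma}\Ad(\sigma)\fh$.

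For $i\geq1$, the map $1+q^iY\mapsto Y$ identifies $K_q(q^i)/K_q(q^{i+1})$ with $\fg$. The image of $\Sigma\cap K_q(q^i)$ is a $\Sigma$-stable subgroup containing $\fh$, so it contains $\fs$. As $\Sigma$ is open, $\fs=\fg$ would imply $\Sigma\supset K_q(q)$. So assume that $\fs\neq\fg$.

We first show that $\fs$ is a Lie algebra. Let $e,f$ be a hyperbolic pair in $\bar T$. For $t,t'\in\bar T$ orthogonal to $e$ and $f$, we have $[e\wedge t,f\wedge t']=t\wedge t'+(t,t')\,e\wedge f$. So the elements $Y=e\wedge t$ and $Y=f\wedge t$ generate $\fh$. They satisfy $Y^3=0$. For $u\in\F_q$, the element $\exp(uY)$ is a square in $\SO(\bar T)$, so it lifts to $H_q$ and preserves $\fs$. Now $\Ad(\exp uY)$ is a polynomial in $u$ of degree at most $4<q$, with linear coefficient $\mathrm{ad}\,Y$. Hence $[\fh,\fs]\subset\fs$. By $\Sigma$-invariance, $[\fs,\fs]\subset\fs$.

As an $\fh$-module, $\fg/\fh=(\bar T\otimes\bar W)\oplus\wedge^2\bar W$. Here $\bar T$ is absolutely irreducible and nontrivial, and $\wedge^2\bar W$ is trivial. Therefore
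\[
\fs=\fh\oplus(\bar T\wedge\bar W_1)\oplus\fs_0
\]
for subspaces $\bar W_1\subset\bar W$ and $\fs_0\subset\wedge^2\bar W$. For $t\in\bar T$ and $w,w'\in\bar W$ we have $[t\wedge w,t\wedge w']=(t,t)\,w\wedge w'$. Since $\fs\neq\fg$, it follows that $\bar W_1\neq\bar W$. For $Y\in\fs_0$ we have $[Y,t\wedge w]=t\wedge Yw$, so $\fs_0$ preserves $\bar W_1$. Thus $\bar V_1=\bar T\oplus\bar W_1$ is $\fs$-stable. It is the smallest $\fs$-stable subspace that contains $\bar T$, because $(t\wedge w)(t)=(t,t)w$.

An $\fh$-stable subspace of $\bar V$ either contains $\bar T$ or is orthogonal to it. Apply this to the $\fs$-stable subspace $\sigma\bar V_1$, for $\sigma\in\Sigma$. In the first case $\sigma\bar V_1=\bar V_1$, by minimality. In the second case $(\sigma\bar V_1)^\perp$ is $\fs$-stable and contains $\bar T$, so $\sigma\bar V_1\perp\bar V_1$. So distinct translates of $\bar V_1$ are orthogonal. Each contains a nonzero nondegenerate subspace, so there are at most $n$ of them. Finally, the stabilizer of $\bar V_1$ in $\Sigma$ preserves $\bar V_1^\perp$, which is a nonzero subspace of $\bar W$.
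\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lift}]
Put $W^{(0)}=W$ and
\[
W^{(i+1)}=\{w\in W:\ g'_tw\in g_tW^{(i)}\text{ for all }t\leq s\}.
\]
This sequence decreases, and it is constant as soon as two terms agree. Hence $W^{(m)}=W_s$.

Consider families $\mathbf w=(w_u)$ of vectors of $W$, indexed by the words $u$ of length at most $m$ in the letters $1,\dots,s$. Define a positive semidefinite quadratic form on such families by
\[
\Phi(\mathbf w)=\sum_{|u|<m}\ \sum_{t\leq s}Q(g'_tw_u-g_tw_{ut}).
\]
The map $\mathbf w\mapsto w_\emptyset$ is an isomorphism from the radical of $\Phi$ onto $W^{(m)}=W_s$.

Both $g_t$ and $g'_t$ map $M$ into the lattice $g_tL$. So $\Phi$ is integer-valued on families of vectors of $M$. The vectors of a reduced basis of $M$ have $Q$-value $O(\Delta)$. In the corresponding coordinates, the Gram matrix of $\Phi$ is therefore an integer matrix with $O(1)$ rows and with entries $O(\Delta)$. By Cramer's rule, its kernel is spanned by integer vectors with entries at most $\Delta^C$. This gives $d(W_s)\leq\Delta^C$.

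If $W_s=0$, then $\det\Phi$ is a nonzero integer of size at most $\Delta^C$. Suppose that the elements $(g_t^{-1}g'_t)_q$ preserve a nonzero subspace of $M/qM$. Choose $w_\emptyset\in M$ that reduces to a nonzero vector of this subspace. Then choose, recursively, $w_{ut}\in M$ congruent to $(g_t^{-1}g'_t)_qw_u$ modulo $q$. All the vectors $g'_tw_u-g_tw_{ut}$ lie in $q\,g_tL$. So $\mathbf w$ is a nonzero vector in the radical of $\Phi$ modulo $q$, and $q$ divides $\det\Phi$. There are $O(\log\Delta)$ such primes.
\end{proof}

\section{Almost all forms in a genus}

In this section we prove Theorem \ref{thm:almostall}, with the notation of Section \ref{sec:implies}. By \eqref{eq:genus}, it suffices to bound each mean over the lattices $xL$ with $x\in X$, uniformly for $L$ in the genus.

\subsection{Proof of part (1).}

We may assume that $R(\tau)\geq1$. Put $K=K^+(L)$, and let $\sP_\tau$ be the orbit of $\tau$ under $\prod_p\Or(L_p)$. Then $r_\tau(xL)=r_{\sP_\tau}(x)$, and $\bar r_\tau=\vol(\sP_\tau)$ as before. The set $\sP_\tau$ is a finite union of $K$-orbits $\sO$. By convexity, it suffices to bound $\|r_{\sO}/\vol(\sO)-1\|_1$ for each of them.

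By Lemma \ref{lem:unfold}, after replacing $L$ by $gL$, we may assume that $M=L\cap W$ and that $\sO$ is the orbit of the inclusion. The quantity to be bounded is then $\|\mu_W-\mu\|_K$. Let $U\subset W$ attain the minimum $R$ in Proposition \ref{prop:mean}, and put $M'=L\cap U$. Let $\sO'$ be the $K$-orbit of the inclusion of $M'$. Lemma \ref{lem:unfold}, applied to $M'$, gives $R=\vol(\sO')$.

The image of $K_p$ is a normal subgroup of $\Or(L_p)$ of index at most $16$. If $p\nmid2D\,d(U)$, then $(L_U)_p$ is unimodular of rank at least $3$, and so its orthogonal group meets every coset of this image \cite[92:5]{OMeara}. It follows that $\sP_{\tau|M'}$ is a union of at most $16^{\omega(2Dd(U))}$ translates of $\sO'$, where $\omega$ counts prime factors. These translates have equal volume. Therefore
\[
R(\tau)\leq\bar r_{\tau|M'}\ll(D\,d(U))^{\eps}R.
\]
On the other hand, $\sO'$ contains the $K(L)$-orbit of the inclusion. So Lemma \ref{lem:unfold} and \eqref{eq:crude} give $R\gg d(U)^{1/2}D^{-n}$. Eliminating $d(U)$ and renaming $\eps$, we get $R\gg D^{-\eps}R(\tau)^{1/2}$. Part (1) now follows from Proposition \ref{prop:mean}. \qed

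\subsection{Proof of part (2).}

As in Section \ref{sec:implies}, it suffices to bound $\|\mu_W-\mu\|_{K(L)}$ when $L\cap W=M$. For $U\subset W$, the group $(L^{\#}\cap U)/(L\cap U)$ embeds both in $L^{\#}/L$ and in $M^{\#}/M$. So its order divides $D_0$. By Hermite's inequality, $d^{\#}(U)\geq y^{\dim U}$ with $y=c\min(Q')/D_0^2$.

Define $N>0$ by $DN^2=y^{k-1}$. If $N<1$, the asserted bound is trivial. Otherwise \eqref{eq:hyp} holds, and Proposition \ref{prop:point} gives
\[
\|\mu_W-\mu\|_{K(L)}=2\max_E|\mu_W(E)-\mu(E)|\ll(DN)^{\eps}N^{-\theta_k}.
\]
Since $N^{\theta_k}=(y/D^{1/(k-1)})^{\delta_k}$, this is the assertion. \qed

\section{Sharpness and problems}\label{sec:problems}

For a large prime $p$, let $Q_p=x_1^2+\dots+x_{n-1}^2+px_n^2$. It has discriminant $D=2^np$.

\begin{enumerate}
\item The exponent $1/(k-1)$ in Theorem \ref{thm:almostall}.

Let $Q'=t_1y_1^2+\dots+t_my_m^2$, where the $t_i\neq p$ are distinct primes, congruent to $1$ modulo $8$, in an interval $[T,2T]$. Then $Q'$ is locally primitively representable by $Q_p$, and $D_0=2^m$. The product of the finite local densities is bounded, so Siegel's formula gives $\bar r(Q_p,Q')\ll(T^{k-1}/D)^{m/2}$. If $T=o(D^{1/(k-1)})$, almost no form in the genus represents $Q'$.

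\item The exponent $\delta_k$.

Take $m=1$, so that $n=k+1$. The form $Q_p$ represents $1$, while the mean number of representations of $1$ over its genus is $O(p^{-1/2})$. So its theta series differs from the genus average by a nonzero cusp form of weight $n/2$. By the Rankin--Selberg method, the $t$-th coefficient of this cusp form is not $O(t^{\alpha})$ for any $\alpha<(n-2)/4$. The main term is $O(t^{n/2-1+\eps})$. Summing the primitive counts over the square divisors of $t$, we see that no saving larger than $(n-2)/4=(k-1)/4$ is possible.

This example does not exclude a larger saving when $m$ is large. We do not know how to obtain one.

\item The exponent $A$.

For $m=1$ and $n\geq10$, Watson \cite{Watson} proved the bound $c(Q)\ll_nD$ for not necessarily primitive representations, and this is best possible; see \cite{BD}. One would like Theorem \ref{thm:main} to hold with $A$ independent of $n$. We have this only when $k\gg n$, or for almost all forms in the genus. The loss occurs at a single point: in Section \ref{sec:implies} we divide by the square root of the measure of one class, and that measure can be as small as $D^{-(n-1)/2}$.
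\end{enumerate}

\appendix
\section{Spectral and volume estimates}

\subsection{Decay of matrix coefficients.}\label{app:decay}

Let $p\nmid2D$. Let $T\subset L_p$ be a unimodular sublattice of rank $3$. It has a basis $e,f,u$, where $e,f$ is a hyperbolic pair orthogonal to $u$. Put $S=\Spin(T\otimes\Q_p)\cong\SL_2(\Q_p)$, and let $S_0\cong\SL_2(\Z_p)$ be the stabilizer of $T$. Let $a\in S$ act on $e,f,u$ by $p^2,p^{-2},1$. The next lemma collects known results.

\begin{lemma}\label{lem:tempered}
The representation of $S$ on $L^2_0(X)$ is tempered. Consequently, if the $S_0$-translates of each of $F,F'\in L_0^2(X)$ span a space of dimension at most $N$, then
\[
|\langle a^jF,F'\rangle|\leq N(2j+1)p^{-j}\|F\|_2\|F'\|_2\qquad(j\geq0).
\]
\end{lemma}

\begin{proof}
We use two theorems of \cite{CHH}. First, a unitary representation is tempered if a dense set of vectors have matrix coefficients in $L^{2+\eps}$ for all $\eps>0$. Second, a tempered representation satisfies $|\langle gF,F'\rangle|\leq N\,\Xi(g)\|F\|\|F'\|$, where $\Xi$ is the Harish-Chandra function. As $\Xi(a^j)\leq(2j+1)p^{-j}$, only temperedness has to be proved.

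Suppose that $n=3$, or that $n=4$ and $D$ is not a square. Then $\G$ is the norm one group of a totally definite quaternion algebra, over $\Q$ or over a real quadratic field respectively. Each irreducible constituent of $L^2_0(X)$ occurs in the restriction of an infinite-dimensional automorphic representation of the multiplicative group \cite{LL}. By \cite{JL}, that representation corresponds to a holomorphic cusp form of parallel weight $2$. Such forms are tempered at every finite place, by Eichler, Shimura and Deligne over $\Q$ and by Blasius \cite{Blasius} in general. Restriction to the closed subgroup $S$ preserves temperedness.

If $n=4$ and $D$ is a square, then $\G$ is a product of two such groups over $\Q$, and $S$ projects isomorphically onto the $\Q_p$-points of each. A constituent of $L^2_0(X)$ is a tensor product in which at least one factor is tempered. So it is tempered for $S$.

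Suppose that $n\geq5$; compare \cite{Oh}. Choose a hyperbolic pair $e',f'\in L_p$ orthogonal to $e,f$. Choose $u'\in L_p$ orthogonal to all four vectors, with $Q(u')$ a unit. Let $T'=\langle e,f,u'\rangle$, and let $S'$ be its spin group, which contains $a$. The group $S'$ normalizes the unipotent group $\mathscr U=\exp(e'\wedge(T'\otimes\Q_p))\cong\Q_p^3$. By strong approximation and the Howe--Moore theorem \cite{HM}, $\mathscr U$ fixes no nonzero vector of $L^2_0(X)$. By Mackey's theory, $L^2_0(X)$ is then a direct integral of representations of $S'$ induced from stabilizers of nontrivial characters of $\mathscr U$. These stabilizers are abelian, so $L^2_0(X)$ is tempered for $S'$.

Hence every $K^+(L)_p$-finite vector $F$ satisfies $|\langle\sigma a^j\sigma'F,F\rangle|\ll_F(j+1)p^{-j}$, uniformly for $\sigma,\sigma'\in K^+(L)_p$. The set $S_0a^jS_0$ has volume $\asymp p^{2j}$. So this matrix coefficient lies in $L^{2+\eps}(S)$, as required.
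\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gap}]
Choose $T$ inside $(L_W)_p$, and let $a_p=a$. For (1), apply Lemma \ref{lem:tempered} to the lattice $L_W$, with $N=j=1$. For (2), apply it to $L$, with $N=p^3$ and $j=4$, and note that $9/p\leq1/2$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:amplifier}.}\label{app:amplifier}

We shall choose a unimodular sublattice $T\subset(L_W)_\ell$, a sublattice $\Lambda\subset T$ of index $\ell^s$, and a compact group $J\subset\Spin(T\otimes\Q_\ell)$ that preserves $\Lambda$. The lattice $L'$ is obtained from $L$ by replacing the orthogonal summand $T$ of $L_\ell$ by $\Lambda$. Then $L'^{\#}\cap W=L^{\#}\cap W$. Lemma \ref{lem:tempered} applies both to $L^2_0(X)$ and to $L^2_0(X_W)$, and we work in either space.

\subsubsection{The case $k\leq4$.}
Take $T=\langle e,f,u\rangle$ as above, with $p=\ell$. Let $\Lambda=\langle\ell^2e,f,\ell u\rangle$, which has index $\ell^3$, and let $J$ be its stabilizer in $S$. The lattice $\ell^{-1}\Lambda$ is a neighbor of $T$ in the tree of $S$. So a proportion $1/(\ell+1)$ of $J$ lies in $S_0$, and the rest lies in $S_0aS_0$. If $F$ is a unit vector fixed by $S_0$, then
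\[
\|\Pi_JF\|^2=\int_J\langle hF,F\rangle\,dh\leq\frac1{\ell+1}+\frac3\ell.
\]
This suffices, as $s\theta_k=1/2$.

\subsubsection{The case $k\geq5$.}
Here $s\geq2$, $2s+1\leq k$, and $s\theta_k=(s-1)/2$. Take
\[
T=\langle e_1,f_1\rangle\perp\dots\perp\langle e_s,f_s\rangle\perp\langle u\rangle,\qquad\Lambda=\langle e_1,\ell f_1,\dots,e_s,\ell f_s,u\rangle,
\]
where each $e_i,f_i$ is a hyperbolic pair and $Q(u)$ is a unit. The group $\Spin(T\otimes\Q_\ell)$ is split and simply connected of type $B_s$. We use its affine Tits system \cite{Tits}. The Iwahori subgroup is the stabilizer of $T$ and of the flag $\langle e_1\rangle\subset\dots\subset\langle e_1,\dots,e_s\rangle$ modulo $\ell$. The simple affine roots are
\[
\alpha_0=1-x_1-x_2,\qquad\alpha_i=x_i-x_{i+1}\ \ (1\leq i<s),\qquad\alpha_s=x_s.
\]
Let $P_i$ be the minimal parahoric subgroup attached to $\alpha_i$. Let $J_i$ be the group generated by the $P_j$ with $j\neq i$. Then $J_0$ is the stabilizer of $T$. We take $J=J_s$. This is the stabilizer of the vertex $(\frac12,\dots,\frac12)$, and it preserves $\Lambda$.

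Let $2\leq i<s$. The roots $\alpha_0,\dots,\alpha_{i-1}$ are orthogonal to $\alpha_{i+1},\dots,\alpha_s$. So $J_i=P_{<i}P_{>i}$, where the two factors are generated by the $P_j$ with $j<i$ and with $j>i$. Since $P_{<i}\subset J_{i+1}$ and $P_{>i}\subset J_0$, we have $\Pi_{J_{i+1}}\Pi_{J_i}\Pi_{J_0}=\Pi_{J_{i+1}}\Pi_{J_0}$. Hence
\[
\Pi_{J_s}\Pi_{J_0}=\Pi_{J_s}\Pi_{J_{s-1}}\cdots\Pi_{J_2}\Pi_{J_0}.
\]
The right side has $s-1$ pairs of adjacent factors. It therefore suffices to prove
\begin{equation}\label{eq:angle}
\|\Pi_{J_j}\Pi_{J_i}\|\ll\ell^{-1/2}\qquad(i\neq j).
\end{equation}

We use angles between spaces of fixed vectors, in the manner of Dymara and Januszkiewicz \cite{DJ}. For $i\neq t$, let $P_{it}$ be the compact group generated by $P_i$ and $P_t$. The incidence graph between $P_{it}/P_i$ and $P_{it}/P_t$ is $(\ell+1)$-regular. It is a complete bipartite graph, or the graph of a projective plane, or that of a generalized quadrangle. Its second eigenvalue is accordingly $0$, $\sqrt\ell$ or $\sqrt{2\ell}$ \cite{FH}. So $\|\Pi_{P_i}\Pi_{P_t}-\Pi_{P_{it}}\|\ll\ell^{-1/2}$. In particular $\Pi_{P_i}$ and $\Pi_{P_t}$ commute up to $O(\ell^{-1/2})$.

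Let $F$ be a unit vector fixed by $J_i$, and put $F'=\Pi_{P_i}F$. By what we have just shown, $\|\Pi_{P_t}F'-F'\|\ll\ell^{-1/2}$ for every $t$. So each element of each $P_t$ moves $F'$ by $O(\ell^{-1/2})$. Let $a$ be the element attached to $\langle e_1,f_1,u\rangle$ in Section \ref{app:decay}. By the Bruhat decomposition, $a$ and all elements of $J_0$ are products of $O(1)$ elements of the groups $P_t$. Hence $F''=\Pi_{J_0}F'$ satisfies
\[
\|F''-F'\|+\|aF''-F''\|\ll\ell^{-1/2}.
\]
Lemma \ref{lem:tempered} gives $\|aF''-F''\|^2\geq2(1-3/\ell)\|F''\|^2\geq\|F''\|^2$. Thus $\|F'\|\ll\ell^{-1/2}$. For $j\neq i$ we have $P_i\subset J_j$, so $\Pi_{J_j}F=\Pi_{J_j}F'$. This proves \eqref{eq:angle}. \qed

\subsection{Proof of Lemma \ref{lem:mass}.}\label{app:volume}

By \eqref{eq:dets} we may assume that $U=0$. Put $K=K(L)$. We define Haar measures at all places, on $\G$ and on $\SO_V$, by the invariant form that takes the value $1$ on a basis of $\wedge^2L$. The Tamagawa number of $\G$ is $1$ \cite{Weil}, so
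\[
v_K(0)\cdot\vol(\G(\R))\prod_p\vol(K_p)=1.
\]
The lattice $\wedge^2L$ has covolume $D^{(n-1)/2}$, so $\vol(\G(\R))\asymp D^{-(n-1)/2}$. For $p\nmid2D$, we have $\vol(K_p)=p^{-\dim\G}\,\#\G(\F_p)=1+O(p^{-2})$. Since $C^{\omega(2D)}\ll D^{\eps}$, it remains to show that $\vol(K_p)\asymp1$ for every $p$.

Let $\sR=\Hom(L_p^{\#},L_p)$. It is an ideal in the ring of endomorphisms that preserve both $L_p$ and $L_p^{\#}$, and its skew-adjoint elements form $\wedge^2L_p$. Put $\Gamma=\SO_V(\Q_p)\cap(1+\sR)$. The map $K_p\to\Gamma$ has kernel of order $2$ and cokernel of order at most $8$. So it suffices to show that $\vol(\Gamma)\asymp1$. We use the Cayley transform $Y\mapsto(1+Y)(1-Y)^{-1}$, whose Jacobian is $2^{\dim\G}\det(1-Y)^{1-n}$.

This transform maps $p\wedge^2L_p$ bijectively onto $\Gamma\cap(1+2p\sR)$, a subgroup of index at most $(2p)^{n^2}$ in $\Gamma$. This settles the primes $p\leq2n$.

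Let $p>2n$. The transform is then a measure-preserving bijection
\[
\{Y\in\wedge^2L_p:\ \det(1-Y)\in\Z_p^\times\}\longrightarrow\{g\in\Gamma:\ \det(1+g)\in\Z_p^\times\}.
\]
The first set has measure between $1/2$ and $1$, because $\det(1-Y)$ is a polynomial of degree at most $n$ with constant term $1$. So we need only show that the second set is a proportion $\gg1$ of $\Gamma$.

The group $\Gamma$ acts trivially on the radical of $L/pL$. It maps onto $\SO(\bar V_0)$, where $\bar V_0$ is the quotient by the radical, because the unimodular Jordan component of $L_p$ splits off. The second set is the preimage of the set of elements of $\SO(\bar V_0)$ that do not have the eigenvalue $-1$. Let $t=\dim\bar V_0$. The Cayley transform over $\F_p$ shows that there are at least $\frac12p^{t(t-1)/2}$ such elements, while $\#\SO(\bar V_0)\ll p^{t(t-1)/2}$. \qed

\end{document}
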